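\documentclass[a4paper,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\P}{\mathbb{P}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\sgn}{sgn}

\title[A sharp Yamada--Watanabe criterion for Volterra equations]{A sharp Yamada--Watanabe criterion for singular stochastic Volterra equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The moduli of continuity that guarantee pathwise uniqueness for one-dimensional stochastic Volterra equations with kernel $(t-s)^{-\alpha}$, $\alpha\in(0,\frac12)$, are characterized by two integral tests, one for each coefficient. In particular, a unique strong solution exists for every Lipschitz drift and every diffusion coefficient that is H\"older continuous of the critical order $\frac1{2(1-\alpha)}$, and the largest admissible logarithmic correction to this order is identified.
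\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the stochastic Volterra equation (SVE)
\begin{equation}\label{eq:SVE}
X_t=x_0(t)+\int_0^t(t-s)^{-\alpha}\mu(s,X_s)\dd s+\int_0^t(t-s)^{-\alpha}\sigma(s,X_s)\dd B_s,\quad t\in[0,T],
\end{equation}
where $\alpha\in(0,\frac12)$ and $B$ is a one-dimensional Brownian motion. We determine exactly how regular the coefficients have to be in the space variable to ensure pathwise uniqueness. For Lipschitz drifts the answer is as follows: pathwise uniqueness holds for all $\sigma$ with a given concave modulus of continuity $\rho$ if and only if
\begin{equation}\label{eq:test}
\int_0^1\Big(\frac{x^{\xi_*}}{\rho(x)}\Big)^{\nu}\frac{\dd x}{x}=\infty,
\qquad\text{where}\quad
\xi_*:=\frac1{2(1-\alpha)},\quad \nu:=\frac{2(1-\alpha)^2}{(1-2\alpha)(2-\alpha)}.
\end{equation}
This is the counterpart for \eqref{eq:SVE} of the condition $\int_0^1\rho(x)^{-2}\dd x=\infty$, which Yamada and Watanabe \cite{YW71} found for $\alpha=0$.

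Equations of this form with non-Lipschitz $\sigma$ describe the variance in rough volatility models \cite{ER19,ALP19}. For singular kernels, well-posedness is classical when the coefficients are Lipschitz or nearly so \cite{CD01,Wan08}. For regular kernels the solutions are semimartingales, and $\frac12$-H\"older continuity of $\sigma$ suffices \cite{PS23a}. Mytnik and Salisbury \cite{MS15} proved pathwise uniqueness for \eqref{eq:SVE} when $\sigma$ is H\"older continuous of order $\xi>\xi_*$ and the drift does not depend on the solution. Pr\"omel and Scheffels \cite[Theorem~2.3]{PS22} extended this to time-dependent $\sigma$ and Lipschitz $\mu$, under the additional hypothesis that the ratio $(\mu(t,x)-\mu(t,y))/(\sigma(t,x)-\sigma(t,y))$ is locally bounded.

Counterexamples are recent. Neuman \cite{Neu26} and Huber \cite{Hub26a} disproved pathwise uniqueness for the rough Heston model. Xiong and Zheng \cite{XZ26} and Huber \cite{Hub26b} did so for $\sigma(x)=(x^+)^\xi$ throughout the range $\frac12\le\xi<\xi_*$, and \cite{XZ26} also covers $\xi<\frac12$. The endpoint $\xi=\xi_*$ is left open in both papers. In \cite{Hub26b} it is conjectured that uniqueness holds there, and it is shown that uniqueness can fail there if the kernel is enlarged by a logarithmic factor. For the stochastic heat equation, the corresponding endpoint $\frac34$ was settled by Li, Xiong and Yang \cite{LXY26}.

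Our results remove the ratio hypothesis of \cite{PS22}, prove the conjecture of \cite{Hub26b}, and close the remaining gap between uniqueness and non-uniqueness. For instance, the modulus $x^{\xi_*}(\log\frac1x)^\beta$ guarantees uniqueness precisely when $\beta\le1/\nu$. The drift may have any modulus satisfying the Osgood condition for Abel equations, which goes back to Gripenberg \cite{Gri81}.

Several ingredients come from earlier work. We convolve the equation with the resolvent of the first kind and restart it, as in \cite{ALP19,XZ26}. On short intervals we split the difference of two solutions into the solution of a linear equation and a remainder; this is the linear comparison method of \cite{LXY26}. The counterexample uses alternating immigration in the spirit of Burdzy, Mueller and Perkins \cite{BMP10}, together with times at which a singular integral of the past is bounded, which are also central in \cite{XZ26}. The main new ingredients are an induction over time scales (Proposition~\ref{prop:gain}) and a matching bound on the area under a non-negative solution (Lemma~\ref{lem:area}). These two estimates produce the exponent $\nu$.

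\medskip
\noindent\textbf{Organization of the paper:} The results are stated in Section~\ref{sec:main}. Section~\ref{sec:proof} derives pathwise uniqueness from four steps, which are carried out in Sections~\ref{sec:step1}--\ref{sec:step4}. The counterexamples are constructed in Section~\ref{sec:non}.

\section{Main results}\label{sec:main}

Fix $\alpha\in(0,\frac12)$ and $T\in(0,\infty)$. All filtered probability spaces satisfy the usual conditions. A \emph{modulus} is a continuous, concave, non-decreasing function on $[0,\infty)$ that vanishes exactly at $0$. Requiring concavity is harmless, since the modulus of continuity of a function on an interval is within a factor $2$ of its least concave majorant.

\begin{assumption}\label{ass}
Let $\varkappa$ and $\rho$ be moduli. The function $x_0\colon[0,T]\to\R$ is continuous, and $\mu,\sigma\colon[0,T]\times\R\to\R$ are measurable and satisfy:
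\begin{enumerate}
\item[(i)] $|\mu(t,x)|+|\sigma(t,x)|\le C(1+|x|)$ for some $C$ and all $t,x$;
\item[(ii)] for every $R>0$ there is $C_R$ such that, for $t\in[0,T]$ and $x,y\in[-R,R]$,
\[
|\mu(t,x)-\mu(t,y)|\le C_R\varkappa(|x-y|),\qquad|\sigma(t,x)-\sigma(t,y)|\le C_R\rho(|x-y|).
\]
\end{enumerate}
\end{assumption}

The condition on $\varkappa$ that accompanies \eqref{eq:test} is
\begin{equation}\label{eq:osgood}
\int_0^1\Big(\frac{x}{\varkappa(x)}\Big)^{\frac1{1-\alpha}}\frac{\dd x}{x}=\infty.
\end{equation}
It holds in the Lipschitz case $\varkappa(x)=x$.

A \emph{solution} is a continuous adapted process satisfying \eqref{eq:SVE}. This covers the $L^p$-solutions of \cite{PS22}, which have continuous modifications by \cite[Lemma~2.5]{PS22}. \emph{Pathwise uniqueness} means that two solutions on the same filtered space with the same Brownian motion are indistinguishable. A solution is \emph{strong} if it is adapted to the augmented filtration of $B$.

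\begin{theorem}\label{thm:main}
Suppose Assumption~\ref{ass}, where $\rho$ satisfies \eqref{eq:test} and $\varkappa$ satisfies \eqref{eq:osgood}. Then pathwise uniqueness holds for the SVE~\eqref{eq:SVE}.
\end{theorem}

Neither of the two conditions can be weakened.

\begin{theorem}\label{thm:non}
Let $\rho$ and $\varkappa$ be moduli and $x_0\equiv0$.
\begin{enumerate}
\item[(i)] Suppose that \eqref{eq:test} fails. Let $\sigma(t,x)=\sgn(x)\rho(|x|)$ and $\mu\equiv\mu_0$ for a constant $\mu_0\ge0$. Then, on some filtered space, \eqref{eq:SVE} has two solutions with the same Brownian motion that differ with positive probability. If $\mu_0>0$, both can be chosen non-negative. If $\mu_0=0$, uniqueness in law fails as well.
\item[(ii)] Suppose that \eqref{eq:osgood} fails. Let $\mu(t,x)=\varkappa(|x|)$ and $\sigma\equiv0$. Then \eqref{eq:SVE} has a non-zero solution besides the zero solution.
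\end{enumerate}
\end{theorem}

\begin{corollary}
For moduli $\varkappa$ and $\rho$, the following are equivalent:
\begin{enumerate}
\item[(a)] \eqref{eq:test} and \eqref{eq:osgood} hold;
\item[(b)] for all $x_0,\mu,\sigma$ satisfying Assumption~\ref{ass}, the SVE~\eqref{eq:SVE} has a strong solution and pathwise uniqueness holds.
\end{enumerate}
\end{corollary}

\begin{proof}
The coefficients in Theorem~\ref{thm:non} satisfy Assumption~\ref{ass}, so (b) implies (a). Assume (a). Passing to $X-x_0$, we may take $x_0\equiv0$. By \cite[Theorem~3.3]{PS23b}, the SVE~\eqref{eq:SVE} has a weak solution whenever the coefficients are measurable, of linear growth, and continuous in $x$ uniformly on compact subsets of $[0,T]\times\R$. Weak existence and pathwise uniqueness imply strong existence by \cite[Theorem~1.5]{Kur14}. Hence (b) follows from Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}
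If $\rho(x)=x^{\xi_*}(\log\frac1x)^\beta$ near $0$, then \eqref{eq:test} holds if and only if
\[
\beta\le\frac{(1-2\alpha)(2-\alpha)}{2(1-\alpha)^2}.
\]
In particular, Theorem~\ref{thm:main} applies to every locally $\xi$-H\"older $\sigma$ of linear growth with $\xi\in[\xi_*,1]$. The bound on $\beta$ tends to $1$ as $\alpha\downarrow0$, whereas the Yamada--Watanabe condition allows only $\beta\le\frac12$. The reason for this discontinuity is explained in Section~\ref{sec:proof}.
\end{remark}

Throughout we write $\gamma:=1-\alpha$, $H:=\frac12-\alpha$, $\theta:=\gamma/(1+\gamma)$ and
\[
K(t):=t^{-\alpha},\qquad L(t):=\frac{\sin\pi\alpha}{\pi}\,t^{-\gamma},\qquad J(t):=-L'(t)=J(1)\,t^{-1-\gamma}.
\]
Then $K*L\equiv1$ and $\int_0^tL\le t^\alpha$, where $*$ is convolution on $[0,\infty)$. The process $\int_0^tK(t-s)(f_s\dd s+h_s\dd B_s)$ is denoted by $K*(f\dd t+h\dd B)$. For a stopping time $S$, the symbols $\P_S$, $\E_S$ and $\|\cdot\|_{p,S}$ stand for probability, expectation and $L^p$-norm conditional on $\F_S$. Stopping times called $S,S',S_1,\dots$ are bounded. The notation $\lesssim$ hides a constant that depends only on $\alpha$, unless stated otherwise.

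\section{Proof of pathwise uniqueness}\label{sec:proof}

With a modulus $\rho$ and a height $a>0$ we associate
\begin{equation}\label{eq:scales}
\tau(a):=\Big(\frac a{\rho(a)}\Big)^{1/H},\qquad
m(a):=\rho(a)\sqrt{\tau(a)}=a\tau(a)^\alpha,\qquad
q(a):=\frac{\tau(a)}{m(a)}=\frac{\tau(a)^\gamma}a.
\end{equation}
The function $\tau$ is continuous and non-decreasing. Moreover, $q(a)^\theta=(a^{\xi_*}/\rho(a))^\nu$, so \eqref{eq:test} reads
\begin{equation}\label{eq:qtest}
\int_0^1q(a)^\theta\frac{\dd a}a=\infty.
\end{equation}

The following heuristic picture guides the proofs but is not used in them. Let $D$ be the difference of two solutions, and call $L*|D|$ its mass. An excursion of $D$ of height $a$ lasts for a time $\tau(a)$ and has mass $m(a)$. If mass is created at unit rate at the zeros of $D$, such excursions occur at rate $1/m(a)$ and fill a fraction $q(a)$ of the time. For $\alpha=0$, the Yamada--Watanabe condition says that these fractions are not summable over dyadic $a$. For $\alpha>0$, an excursion that ended a time $x$ ago still pushes $D$ at rate $a\tau(a)J(x)$. This rate exceeds $1$ for a time of order $m(a)q(a)^\theta$, so the relevant fraction is $q(a)^\theta$.

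\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X^1,X^2$ be solutions, $R>0$ and $T_R:=\inf\{t:|X^1_t|+|X^2_t|\ge R\}\wedge T$. Extend $B$ to $[0,\infty)$, enlarging the space if necessary, and set
\[
b_t:=\big(\mu(t,X^1_t)-\mu(t,X^2_t)\big)\one_{\{t<T_R\}},\qquad
h_t:=\big(\sigma(t,X^1_t)-\sigma(t,X^2_t)\big)\one_{\{t<T_R\}}.
\]
These processes are bounded. By the Burkholder--Davis--Gundy (BDG) inequality and Kolmogorov's criterion, $D:=K*(b\dd t+h\dd B)$ has a continuous version, and $\sup_{s\le t}|D_s|$ has moments of all orders. Since $D=X^1-X^2$ on $[0,T_R]$, it suffices to prove $D\equiv0$.

The function $x^{\xi_*}/\rho(x)$ varies by at most a factor $2$ on each dyadic interval. Therefore \eqref{eq:test} is preserved when $\rho$ is replaced by a large multiple of $\rho(x)+x^{\xi_*}$. We may thus assume
\begin{equation}\label{eq:norm}
|h_t|\le\eta\rho(|D_t|),\qquad|b_t|\le C_R\varkappa(|D_t|),\qquad\rho(x)\ge x^{\xi_*},
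\end{equation}
where $\eta\in(0,1]$ is a constant depending only on $\alpha$, fixed in Section~\ref{sec:step2}. In particular, $q\le1$ and $\tau(0+)=0$. We shall show that
\[
G_t:=(L*|D|)(t)-\int_0^t|b_s|\dd s
\]
is a supermartingale.

\textit{Step~1:} After a stopping time $S$, the process $D$ solves an equation of the same type with an additional drift coming from its past. At time $S+x$ this drift is bounded by
\[
c_S(x):=\int_0^SJ(S+x-u)|D_u|\dd u,\qquad x>0.
\]
This is shown in Section~\ref{sec:step1}, along with some facts about linear equations.

\textit{Step~2:} Let $\delta:=H/2$ and $V_\lambda(c):=\lambda^{-1}(1+\lambda c)^{-\delta}$, which decreases in both $\lambda>0$ and $c\ge0$. We say that $\mathcal P(r,\lambda)$ holds if
\[
\E_S[G_{S'}-G_S]\le rV_\lambda(c_S(r))\qquad\text{for all stopping times }S\le S'\le S+r.
\]
Proposition~\ref{prop:base} provides $\epsilon_0\in(0,1]$ such that $\mathcal P(\tau(a),\epsilon_0q(a))$ holds for every $a>0$.

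\textit{Step~3:} Proposition~\ref{prop:gain} shows that $\mathcal P(r,\lambda)$ implies $\mathcal P(3r,\lambda')$ for an explicit $\lambda'>\lambda$.

\textit{Step~4:} The gains of Step~3 add up to the integral in \eqref{eq:qtest}. Consequently, $G$ is a supermartingale, see Proposition~\ref{prop:super}.

\textit{Step~5:} Let $u(t):=\E|D_t|$ and $\bar b(t):=\E|b_t|$. By Step~4, the function $L*(K*\bar b-u)=-\E G$ is non-decreasing and vanishes at $0$. Convolving with $K$ shows that $t\mapsto\int_0^t(K*\bar b-u)$ is non-decreasing. By continuity and Jensen's inequality,
\[
u\le K*\bar b\le C_R\,K*\varkappa(u)=:v.
\]
Suppose that $v\not\equiv0$ on $[0,T]$. For large $k$, let $t_k\le T$ be the first time at which $v=2^{-k}$. Since $K$ is decreasing,
\[
2^{-k}=v(t_k)\le v(t_{k+1})+C_R\,\varkappa(2^{-k})(t_k-t_{k+1})^\gamma/\gamma.
\]
Thus $t_k-t_{k+1}$ is at least a constant times $(2^{-k}/\varkappa(2^{-k}))^{1/\gamma}$. By \eqref{eq:osgood} these numbers are not summable, a contradiction. Hence $u\equiv0$ on $[0,T]$.
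\end{proof}

\section{Step~1: Restarting and linear equations}\label{sec:step1}

Call a progressively measurable process $f$ \emph{admissible} if $\sup_{s\le t}\E[(K*|f|)(s)^p]<\infty$ for all $p,t<\infty$. Let $Y=K*(f\dd t+h\dd B)$, where $f$ is admissible and $h$ is progressive with locally bounded moments of all orders. The stochastic Fubini theorem gives
\begin{equation}\label{eq:mass}
(L*Y)(t)=\int_0^tf_s\dd s+\int_0^th_s\dd B_s,
\end{equation}
and both sides are continuous. Conversely, \eqref{eq:mass} determines $Y$ almost everywhere, since $K*L*Y=\int_0^\cdot Y$. Relations between processes that may be discontinuous are meant $\dd t\otimes\P$-a.e.

For a process $Y$ and a stopping time $S$, put
\[
R^Y_S(x):=\int_0^SJ(S+x-u)Y_u\dd u,\qquad x>0,
\]
so that $c_S=R_S^{|D|}$. If $Y\ge0$, then $\int_0^\infty R^Y_S=(L*Y)(S)$ and
\begin{equation}\label{eq:mono}
R^Y_{S'}(x')\ge R^Y_S(x)\qquad\text{whenever }S'\ge S\text{ and }S'+x'\le S+x.
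\end{equation}
In particular, $R_S^Y$ is then non-increasing. Splitting the convolution at $S$ gives
\begin{equation}\label{eq:split}
(L*Y)(S+x)-(L*Y)(S)=(L*Y_{S+\cdot})(x)-\int_0^xR^Y_S(y)\dd y.
\end{equation}
Together with \eqref{eq:mass}, this yields the restarted equation
\begin{equation}\label{eq:restart}
Y_{S+\cdot}=K*\big((R^Y_S+f_{S+\cdot})\dd t+h_{S+\cdot}\dd B_{S+\cdot}\big).
\end{equation}
Note that $(K*R^Y_S)(x)$ is the integral of $Y$ against a sub-probability measure on $[0,S]$, because $R^1_S\le L$. Hence $R^Y_S$ is admissible if $S$ is deterministic, or if $\sup_{[0,S]}|Y|$ has all moments. Only these two cases will occur.

Now let $\beta$ be bounded and progressive. By Picard iteration, the linear equation
\[
U=K*(f\dd t+\beta U\dd B)
\]
has, for each admissible $f$, a unique solution $U[f]$ with locally bounded moments. It is linear in $f$. By Gr\"onwall's and Young's inequalities, its norm in $L^2(\Omega\times[0,t])$ is at most a constant, depending on $t$ and $\|\beta\|_\infty$, times $\|\int_0^t|f|\|_{L^2(\Omega)}$. The $\sigma$-algebra $\F_0$ need not be trivial.

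\begin{lemma}\label{lem:lin}
For every $p\ge2$ there is $\eta_p\in(0,1]$ such that the following holds whenever $|\beta|\le\eta_p\tau^{-H}$ and $0\le s\le\tau$.
\begin{enumerate}
\item[(i)] If $f\ge0$ is admissible and $\F_0$-measurable and $g:=K*f$, then
\[
\|U[f]_s-g_s\|_{p,0}\le(s/\tau)^Hg_s.
\]
\item[(ii)] If $h'$ is progressive with $|h'|\le h_0$, then the solution of $A=K*((\beta A+h')\dd B)$ satisfies $\|A_s\|_{p,0}\le C_ph_0s^H$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Minkowski's inequality,
\[
(K^2*g^2)(s)^{1/2}\le\int_0^sf(v)\,(K^2*K^2)(s-v)^{1/2}\dd v\lesssim\int_0^sf(v)(s-v)^{H}K(s-v)\dd v\le s^Hg_s.
\]
Write $U[f]=\sum_{k\ge0}U^{(k)}$ with $U^{(0)}=g$ and $U^{(k+1)}=K*(\beta U^{(k)}\dd B)$. The BDG inequality gives
\[
\|U^{(k+1)}_s\|_{p,0}^2\le C_p\|\beta\|_\infty^2\int_0^sK(s-u)^2\|U_u^{(k)}\|_{p,0}^2\dd u.
\]
If $\eta_p$ is small, induction yields $\|U^{(k)}_s\|_{p,0}\le(\frac12(s/\tau)^H)^kg_s$, and (i) follows by summation. For (ii), start the same series from $K*(h'\dd B)$, whose conditional $L^p$-norm at time $s$ is at most a constant times $h_0s^H$.
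\end{proof}

\begin{lemma}\label{lem:pos}
For every bounded progressive $\beta$ and every admissible $f\ge0$, one has $U[f]\ge0$.
\end{lemma}

\begin{proof}
Fix $p>1/H$ and $\tau>0$ with $|\beta|\le\eta_p\tau^{-H}$, and let $s\le\tau$. For $g>0$ and $y\in\R$ we have $|y|\le y+2|y-g|^pg^{1-p}$. So in the setting of Lemma~\ref{lem:lin}~(i),
\[
\E_0|U[f]_s|\le(1+\epsilon(s))g_s,\qquad\epsilon(s):=2(s/\tau)^{pH}.
\]
By linearity, every $\F_0$-measurable admissible $f$, of either sign, satisfies
\begin{equation}\label{eq:L1}
\E_0(L*|U[f]|)(s)\le(1+\epsilon(s))\int_0^s|f|.
\end{equation}

Fix $t>0$. By the $L^2$-bound above, it suffices to treat a bounded adapted step process $f\ge0$ on a dyadic partition of $[0,t]$. Let $U:=U[f]$, $s:=2^{-n}t$ with $n$ large, and $y_j:=\E(L*|U|)(js)$. On $[js,(j+1)s)$, the drift in the restarted equation \eqref{eq:restart} is $\F_{js}$-measurable and bounded in absolute value by $R^{|U|}_{js}+f_{js}$. Hence \eqref{eq:split} and \eqref{eq:L1} give
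\[
y_{j+1}\le(1+\epsilon(s))\Big(y_j+\E\int_{js}^{(j+1)s}f\Big).
\]
Since $2^n\epsilon(s)\to0$, we obtain $\E(L*|U|)(t)\le\E\int_0^tf=\E(L*U)(t)$. Thus $U\ge0$ on $[0,t]$.
\end{proof}

\section{Step~2: Estimates on short intervals}\label{sec:step2}

Fix $p_0:=2/\alpha$ and $p:=2p_0/H$, and let $\eta:=\eta_p$ in \eqref{eq:norm}. As $p_0>1/\alpha$, H\"older's inequality shows that
\begin{equation}\label{eq:holder}
\|\phi_v\|_{p_0,S}\le\Phi\ \text{ for all }v\le s
\qquad\Longrightarrow\qquad
\Big\|\sup_{v\le s}(L*|\phi|)(v)\Big\|_{p_0,S}\lesssim s^\alpha\Phi
\end{equation}
for every process $\phi$ and every $\F_S$-measurable $\Phi$.

Fix $a>0$ and abbreviate $\tau,m,q$ for $\tau(a),m(a),q(a)$. We split $h=\beta D+h'$, where
\[
\beta:=\frac hD\one_{\{|D|>a\}},\qquad h':=h\one_{\{|D|\le a\}}.
\]
Since $\rho(x)/x$ is non-increasing, $|\beta|\le\eta\tau^{-H}$ and $|h'|\le\rho(a)$. Given a stopping time $S$, we apply the results of Section~\ref{sec:step1} to the filtration $(\F_{S+v})_{v\ge0}$ and the shifted processes. By \eqref{eq:restart} and uniqueness for the linear equation,
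\begin{equation}\label{eq:decomp}
D_{S+\cdot}=U[f_+]-U[f_-]+A,\qquad f_\pm:=R_S^{D^\pm}+b^\pm_{S+\cdot},
\end{equation}
where $A$ is as in Lemma~\ref{lem:lin}~(ii). Thus $\|A_v\|_{p,S}\lesssim\rho(a)v^H$ for $v\le\tau$. Note that $f_++f_-=c_S+|b_{S+\cdot}|$ and that $U[f_\pm]\ge0$.

\begin{lemma}\label{lem:second}
With a constant depending only on $\alpha$ and $\|b\|_\infty$,
\[
\Big\|\sup_{v\le\tau}(L*|D_{S+\cdot}|)(v)\Big\|_{2,S}\lesssim m+\int_0^\tau c_S(x)\dd x.
\]
\end{lemma}

\begin{proof}
Let $\bar f:=c_S+\|b\|_\infty$ and $F:=\int_0^\tau\bar f$. Since $\tau\le m$, the quantity $F$ is bounded by a constant times the right-hand side. By Lemma~\ref{lem:pos}, $|D_{S+\cdot}|\le U[\bar f]+|A|$. By \eqref{eq:holder}, the contribution of $|A|$ is $\lesssim\rho(a)\tau^{H+\alpha}=m$. Lemma~\ref{lem:lin}~(i) and Young's inequality give
\[
\E_S\int_0^\tau\beta^2U[\bar f]^2\le4\tau^{-2H}\int_0^\tau(K*\bar f)^2\lesssim F^2.
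\]
Now apply \eqref{eq:mass} to $U[\bar f]$ and use Doob's inequality.
\end{proof}

\begin{proposition}\label{prop:base}
There is $\epsilon_0\in(0,1]$, depending only on $\alpha$, such that $\mathcal P(\tau(a),\epsilon_0q(a))$ holds for all $a>0$.
\end{proposition}

\begin{proof}
First let $s\le\tau$, $S\le S'\le S+s$ and $c:=c_S(s)$. Choose an $\F_S$-measurable sign $\varsigma$ with $R_S^{D^\varsigma}(s)\ge c/2$. Then $f_\varsigma\ge c/2$ on $(0,s]$. By Lemma~\ref{lem:pos}, $U[f_\varsigma]\ge\frac c2W$ there, where $W:=U[1]\geq0$. From \eqref{eq:decomp} we get, on $[0,s]$,
\[
|D_{S+\cdot}|\le U[f_{-\varsigma}]+|U[f_\varsigma]+\varsigma A|\le U[f_++f_-]+\varsigma A+2\phi,\qquad\phi:=\big(|A|-\tfrac c2W\big)^+.
\]
Convolve with $L$ and use \eqref{eq:mass} and \eqref{eq:split}. The drift terms cancel, so $G_{S+v}-G_S$ is at most a martingale starting from $0$ plus $2(L*\phi)(v)$. Therefore
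\[
\E_S[G_{S'}-G_S]\le2\,\E_S\sup_{v\le s}(L*\phi)(v).
\]
The bound $\phi\le|A|$ and \eqref{eq:holder} yield
\begin{equation}\label{eq:crude}
\E_S[G_{S'}-G_S]\lesssim\rho(a)\sqrt s.
\end{equation}

We improve this for large $c$. Let $g_v:=(K*1)(v)\ge v^\gamma$. Then
\[
\phi_v\le|A_v|\one_{\{W_v\le g_v/2\}}+|A_v|^{1+2H}(cv^\gamma/4)^{-2H}.
\]
By Lemma~\ref{lem:lin}~(i), $\P_S(W_v\le g_v/2)\lesssim(v/\tau)^{pH}=(v/\tau)^{2p_0}$. Using the Cauchy--Schwarz inequality and the identity $H(1+2H)=2H\gamma$, we find
\[
\|\phi_v\|_{p_0,S}\lesssim\rho(a)v^H\frac v\tau+\rho(a)^{1+2H}c^{-2H}.
\]
Hence, by \eqref{eq:holder},
\begin{equation}\label{eq:fine}
\E_S[G_{S'}-G_S]\lesssim\rho(a)\sqrt s\,\bigg(\frac s\tau+\Big(\frac{\rho(a)}{c\sqrt s}\Big)^{2H}\bigg).
\end{equation}

Now let $S\le S'\le S+\tau$ and $y:=q\,c_S(\tau)$. On $\{y\le1\}$ we use \eqref{eq:crude} with $s=\tau$. On $\{y>1\}$ let $n:=\lceil y^H\rceil$. This number is $\F_S$-measurable, so we may argue separately for each of its values. Cut $[S,S']$ at the times $S+js$, where $s:=\tau/n$, and apply \eqref{eq:fine} to each piece. By \eqref{eq:mono}, $c\ge c_S(\tau)$ for each piece, and so $\rho(a)/(c\sqrt s)\le\sqrt n/y$. Summing,
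\[
\E_S[G_{S'}-G_S]\lesssim m\big(n^{-1/2}+n^\gamma y^{-2H}\big)\lesssim my^{-H/2}.
\]
In both cases $\E_S[G_{S'}-G_S]\le Cm(1+y)^{-\delta}$ for some $C\ge1$. Since $m=\tau/q$, the claim holds with $\epsilon_0=1/C$.
\end{proof}

\section{Step~3: Passing to the next scale}\label{sec:step3}

Suppose that $\mathcal P(r,\lambda)$ holds. By \eqref{eq:mono},
\begin{equation}\label{eq:piece}
\E_{S_1}[G_{S_2}-G_{S_1}]\le rV_\lambda(c_S(3r))\qquad\text{if }S\le S_1\le S+2r\text{ and }S_1\le S_2\le S_1+r.
\end{equation}
Cutting an interval at $S+r$ and $S+2r$, we see that $\mathcal P(3r,\lambda)$ holds. To do better we use a dichotomy. Either $|D|$ accumulates a large area on $[S,S+2r]$ with non-negligible probability, which lowers the bound for the third piece, or the first piece contributes much less than \eqref{eq:piece} allows.

\begin{proposition}\label{prop:gain}
There is $\epsilon_1\in(0,1]$, depending only on $\alpha$ and $\|b\|_\infty$, with the following property. Suppose that $\mathcal P(r,\lambda)$ holds and that $a>0$ satisfies
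\[
\tau(a)\le r\qquad\text{and}\qquad a\tau(a)\le r^{1+\gamma}/\lambda.
\]
Then $\mathcal P(3r,\lambda(1+\epsilon_1\chi))$ holds, where $\chi:=(\tau(a)/r)^\gamma$.
\end{proposition}

\begin{proof}
Let $S\le S'\le S+3r$, and put
\[
\tau:=\tau(a),\qquad c:=c_S(3r),\qquad w:=c+1/\lambda,\qquad V:=V_\lambda(c),\qquad Q:=\E_S[G_{S'}-G_S].
\]
We have $\chi\le1$ and
\begin{equation}\label{eq:elem}
V\le w\le2(c+V),\qquad m(a)=a\tau^{1-\gamma}\le wr/\chi;
\end{equation}
for the second inequality, distinguish $\lambda c\le1$ from $\lambda c>1$. Since $V_{\lambda(1+t)}\ge(1-2t)V_\lambda$ for $t\ge0$, it suffices to show that
\begin{equation}\label{eq:goal}
Q\le(3-6\epsilon_1\chi)rV.
\end{equation}
Define
\[
I:=\int_S^{S+2r}|D_u|\dd u,\qquad
Y:=\begin{cases}\min\{1,I/(wr^{1+\gamma})\}&\text{if }S'>S+2r,\\1&\text{otherwise.}\end{cases}
\]
Let $\epsilon\in(0,\frac12]$ be a constant to be chosen below. We argue separately on two complementary events in $\F_S$.

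\textit{Case~1: $\E_SY\ge\epsilon\chi$.} We have $c_{S+2r}(r)\ge c+J(3r)I$. On $\{S'>S+2r\}$ this gives $c_{S+2r}(r)+1/\lambda\ge w(1+J(3)Y)$. Let $\epsilon':=1-(1+J(3))^{-\delta}\in(0,1)$. By convexity of $y\mapsto(1+J(3)y)^{-\delta}$,
\[
\one_{\{S'>S+2r\}}V_\lambda(c_{S+2r}(r))\le(1-\epsilon'Y)V.
\]
Cut $[S,S']$ at $S+r$ and $S+2r$. Apply \eqref{eq:piece} to the first two pieces and $\mathcal P(r,\lambda)$ to the third. We obtain $Q\le(3-\epsilon\epsilon'\chi)rV$.

\textit{Case~2: $\E_SY<\epsilon\chi$.} Then $\P_S(S'\le S+2r)\le\epsilon$. By \eqref{eq:split}, $G_{S+v}-G_S=\Theta_v-F_v$, where
\[
\Theta_v:=(L*|D_{S+\cdot}|)(v),\qquad F_v:=\int_0^v\big(c_S(x)+|b_{S+x}|\big)\dd x.
\]
Set
\[
z:=\int_0^\tau c_S(x)\dd x,\qquad\ell:=\frac{16wr}\chi+z,\qquad\zeta:=\inf\{v\ge0:\Theta_v\ge\ell\},
\]
and, for $u\in[0,\tau]$,
\[
\varrho_u:=\min\{\zeta+u,\ r+u,\ S'-S\}\le2r.
\]
For a family $(Z_u)$ of random variables, write $\langle Z_u\rangle:=\tau^{-1}\int_0^\tau\E_SZ_u\dd u$. Let
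\[
\bar F:=\langle F_{\varrho_u}\rangle,\qquad\bar P:=\langle\one_{\{\zeta\le\varrho_u\}}\rangle.
\]
Then $\langle\one_{\{\varrho_u<r\}}\rangle\le\epsilon+\bar P$. Cut $[S+\varrho_u,S']$ at $S+r$ and $S+2r$. The first of the three pieces is present only if $\varrho_u<r$. So \eqref{eq:piece} yields
\begin{equation}\label{eq:Q}
Q\le\langle\Theta_{\varrho_u}\rangle-\bar F+(2+\epsilon+\bar P)rV.
\end{equation}
We establish four estimates for the terms on the right.

\emph{(a) Reaching the level $\ell$.} Cut $[S,S+\zeta\wedge\varrho_u]$ at $S+r$ and apply \eqref{eq:piece}. As $\Theta\ge0$ and $F$ is non-decreasing,
\begin{equation}\label{eq:a}
\ell\bar P\le\langle\Theta_{\zeta\wedge\varrho_u}\rangle\le\bar F+2rV.
\end{equation}

\emph{(b) The overshoot.} On $\{\zeta\le2r\}$ we have
\[
\Theta_{\zeta+v}\le\ell+(L*|D_{S+\zeta+\cdot}|)(v)\qquad\text{and}\qquad\int_0^\tau c_{S+\zeta}\le z+\Theta_\zeta\le2\ell.
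\]
The second bound follows by splitting the integral defining $c_{S+\zeta}$ at $S$. Also $m(a)\le\ell$ by \eqref{eq:elem}. Lemma~\ref{lem:second} therefore provides $C_1\ge1$, depending only on $\alpha$ and $\|b\|_\infty$, such that $\|\sup_{v\le\tau}\Theta_{\zeta+v}\|_{2,S+\zeta}\le C_1\ell$ on this event. Let $M:=16C_1^2$. We have $\Theta_{\varrho_u}<\ell$ unless $\zeta\le\varrho_u$, and $(x-M\ell)^+\le x^2/(M\ell)$. Hence
\begin{equation}\label{eq:b}
\langle(\Theta_{\varrho_u}-M\ell)^+\rangle\le\ell\bar P/16.
\end{equation}

\emph{(c) The truncated mass.} On $\{S'>S+2r\}$ we have $\varrho_u=(\zeta\wedge r)+u$. By Fubini's theorem and $\int_0^\tau L\le\tau^\alpha$,
\[
\frac1\tau\int_0^\tau\Theta_{\varrho_u}\dd u\le\tau^{-\gamma}I\le\frac{\ell I}{wr^{1+\gamma}}
\]
on this event. Thus $\tau^{-1}\int_0^\tau(\Theta_{\varrho_u}\wedge M\ell)\dd u\le M\ell Y$ holds everywhere, and
\begin{equation}\label{eq:c}
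\langle\Theta_{\varrho_u}\wedge M\ell\rangle\le M\epsilon\chi\ell\le M\epsilon(16wr+z).
\end{equation}

\emph{(d) Lower bounds on $\bar F$.} On $\{S'>S+2r\}$ we have $F_{\varrho_u}\ge F_u\ge uz/\tau$, because $c_S$ is non-increasing. So $z\le4\bar F$. Next, $F_{\varrho_u}\ge cr$ when $\varrho_u\ge r$, which gives $\bar F\ge cr(1-\epsilon-\bar P)$. Using $cr\le\ell/16$ and \eqref{eq:a}, we deduce $cr\le3\bar F+rV$. With \eqref{eq:elem} we arrive at
\begin{equation}\label{eq:d}
16wr+z\le100\bar F+64rV.
\end{equation}

Choose $\epsilon:=1/(400M)$. Insert \eqref{eq:b}--\eqref{eq:d} and $rV\le\ell/16$ into \eqref{eq:Q}, and then use \eqref{eq:a}:
\begin{align*}
Q&\le\tfrac14\bar F+\tfrac4{25}rV+\tfrac18\ell\bar P-\bar F+(2+\epsilon)rV\\
&\le\big(2+\epsilon+\tfrac4{25}+\tfrac14\big)rV\le\tfrac52rV.
\end{align*}
In both cases \eqref{eq:goal} holds with $\epsilon_1:=\epsilon\epsilon'/6$.
\end{proof}

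\section{Step~4: Summing over the scales}\label{sec:step4}

\begin{proposition}\label{prop:super}
If \eqref{eq:qtest} and \eqref{eq:norm} hold, then $G$ is a supermartingale.
\end{proposition}

\begin{proof}
Let $r_0:=\tau(1)$, $r_k:=3^{-k}r_0$ and $\lambda_k:=\sup\{\lambda:\mathcal P(r_k,\lambda)\text{ holds}\}$. Since $V_\lambda\le1/\lambda$, it suffices to show that $\lambda_0=\infty$. Suppose not. By \eqref{eq:piece}, the sequence $(\lambda_k)$ is non-increasing, so all $\lambda_k$ are finite. By continuity of $V_\lambda$ in $\lambda$, the suprema are attained.

Choose $a_k'\le1$ with $\tau(a_k')=r_k$; then $a_k'\to0$. Proposition~\ref{prop:base} gives $\lambda_k\ge\epsilon_0r_k^\gamma/a_k'$. Define $a_k$ by
\[
a_k\tau(a_k)=\epsilon_0r_k^{1+\gamma}/\lambda_k.
\]
The right-hand side is at most $a_k'\tau(a_k')$. Hence $a_k\le a_k'$, so $a_k\to0$ and $\tau(a_k)\le r_k$. Proposition~\ref{prop:gain} now yields, for $k\ge1$,
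\[
\lambda_{k-1}\ge\lambda_k(1+\epsilon_1\chi_k),\qquad
\chi_k:=\Big(\frac{\tau(a_k)}{r_k}\Big)^\gamma=\Big(\frac{\epsilon_0q(a_k)}{\lambda_k}\Big)^\theta\le1.
\]
As $(1+t)^\theta\ge1+\theta t/2$ on $[0,1]$, we get $\lambda_{k-1}^\theta-\lambda_k^\theta\ge\frac12\theta\epsilon_1\epsilon_0^\theta\,q(a_k)^\theta$. Therefore $\sum_kq(a_k)^\theta<\infty$.

On the other hand, $\lambda_{k+1}\le\lambda_k$ implies $a_{k+1}\tau(a_{k+1})\ge a_k\tau(a_k)/9$. Since $\tau$ is non-decreasing, $a_{k+1}\ge a_k/9$. The intervals $[a_k/9,a_k]$ thus cover $(0,a_1]$, and $q\le9q(a_k)$ on the $k$-th of them. It follows that $\int_0^{a_1}q(a)^\theta\dd a/a<\infty$, contrary to \eqref{eq:qtest}.
\end{proof}

\section{Proof of non-uniqueness}\label{sec:non}

In Sections~\ref{sub:quiet} and~\ref{sub:alt} we assume that \eqref{eq:test} fails. We first show that a non-negative solution is often \emph{quiet}, in the sense that the drift coming from its past is small. We then perturb the equation at quiet times, with alternating signs.

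\subsection{Quiet times}\label{sub:quiet}

We begin by regularizing $\rho$ from below. Choose $\epsilon>0$ with $[\xi_*-\epsilon,\xi_*+\epsilon]\subset(\frac12,1)$. For $x\in(0,1]$ set
\[
\omega(x):=\frac{x^{\xi_*}}{\rho(x)},\qquad
\tilde\omega(x):=\sup_{0<y\le1}\omega(y)\min\Big\{\frac xy,\frac yx\Big\}^\epsilon,\qquad
\tilde\rho(x):=\frac{x^{\xi_*}}{\tilde\omega(x)}\le\rho(x).
\]
Then $\tilde\rho(x)^2/x$ is non-decreasing and $\tilde\rho(x)/x^{\xi_*+\epsilon}$ is non-increasing. Moreover,
\[
\tilde\omega(2^{-k})^\nu\lesssim\sum_{j\ge0}\omega(2^{-j})^\nu2^{-\epsilon\nu|j-k|},
\]
so the integral in \eqref{eq:test} is finite for $\tilde\rho$ as well. In this subsection $\tau,m,q$ are defined by \eqref{eq:scales} with $\tilde\rho$ in place of $\rho$. Thus
\begin{equation}\label{eq:conv}
\int_0^1q(a)^\theta\frac{\dd a}a<\infty.
\end{equation}

Let $\ell>0$, and let $\bar X\ge0$ be a continuous solution of
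\begin{equation}\label{eq:Xbar}
\bar X=K*(2\ell\dd t+\rho(\bar X)\dd B).
\end{equation}
By linear growth, its moments are locally bounded. Write $R_s:=R_s^{\bar X}$ and $T_1:=\inf\{t:\bar X_t\ge1\}$.

\begin{lemma}\label{lem:area}
For $0\le s<t\le T$ and $a\in(0,1]$,
\[
\E_s\min\Big\{1,\frac1{a\tau(a)}\int_{s\wedge T_1}^{t\wedge T_1}\bar X_u\dd u\Big\}\lesssim\frac F{m(a)},
\qquad F:=2\ell(t-s)+\int_0^{t-s}R_s(x)\dd x.
\]
\end{lemma}

\begin{proof}
We work on $\{T_1>s\}$ and write $X:=\bar X_{s+\cdot}$, $\tau:=\tau(a)$ and $m:=m(a)$. By \eqref{eq:restart} and \eqref{eq:mass}, the process $N:=L*X$ is the sum of $\int\rho(X)\dd B_{s+\cdot}$ and a non-decreasing process, which starts at $0$ and equals $F$ at time $t-s$. Let $\zeta$ be the minimum of $t-s$, $T_1-s$ and the first time at which $N=m$. By optional stopping, $\P_s(N_\zeta=m)\le F/m$. Since $a\tau=m\tau^\gamma$, it remains to prove that
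\begin{equation}\label{eq:areagoal}
\mathcal A:=\E_s\int_0^\zeta X_v\dd v\lesssim\tau^\gamma F.
\end{equation}

Let $\Lambda\ge1$ and $M:=(L-L(\Lambda\tau))^+*X$, so that $0\le M\le N$. Then
\[
\dd M_v=\dd N_v-L(\Lambda\tau)X_v\dd v+\Big(\int_{\Lambda\tau}^{v\vee\Lambda\tau}J(y)X_{v-y}\dd y\Big)\dd v.
\]
The integral of the last term over $[0,\zeta]$ is at most $L(\Lambda\tau)\int_0^\zeta X$. Put
\[
\kappa:=2-2(\xi_*+\epsilon)\in(0,1),\qquad\psi(y):=y-\frac{y^{1+\kappa}}{(1+\kappa)m^\kappa}.
\]
On $[0,m]$ we have $\psi\ge0$ and $0\le\psi'\le1$, and $\psi'$ is absolutely continuous and decreasing. The It\^o--Tanaka and occupation time formulas for $\psi(M)$ give
\begin{equation}\label{eq:ito}
\frac12\,\E_s\int_0^\zeta|\psi''(M_v)|\rho(X_v)^2\dd v\le F+L(\Lambda\tau)\mathcal A.
\end{equation}

Let $x_v:=\frac12(\Lambda\tau)^{-\alpha}M_v$. Then $\int_0^\zeta x_v\dd v\le\frac12\int_0^\zeta X_v\dd v$, and $x_v/a=\frac12\Lambda^{-\alpha}M_v/m\le1$ for $v\le\zeta$. Suppose that $0<v\le\zeta$ and $X_v>x_v$. Then $M_v>0$ by continuity of $X$, and the monotonicity properties of $\tilde\rho$ yield
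\[
\frac{X_v}{\rho(X_v)^2}\le\frac{x_v}{\tilde\rho(x_v)^2}\le\frac a{\tilde\rho(a)^2}\Big(\frac{x_v}a\Big)^{\kappa-1}
\lesssim\Lambda^\alpha\frac{am}{\tilde\rho(a)^2}|\psi''(M_v)|=\Lambda^\alpha\tau^\gamma|\psi''(M_v)|.
\]
Together with \eqref{eq:ito}, this shows that
\[
\mathcal A\le\tfrac12\mathcal A+C\Lambda^\alpha\tau^\gamma F+C\Lambda^{\alpha-\gamma}\mathcal A,
\]
with $C$ independent of $\Lambda$. As $\alpha<\gamma$ and $\mathcal A<\infty$, a large constant $\Lambda$ gives \eqref{eq:areagoal}.
\end{proof}

\begin{proposition}\label{prop:quiet}
As $t\downarrow0$, the integral $R_t(0+)=\int_0^tJ(t-u)\bar X_u\dd u$ tends to $0$ in probability.
\end{proposition}

\begin{proof}
Fix $y>0$. Constants in this proof may depend on $y$ and $\ell$. For small $t$ and $j\ge0$, let $r_j:=2^{-j}t$ and $s_j:=t-r_j$, and define $a_j\in(0,1]$ by $a_j\tau(a_j)=y/J(r_j/2)$. Let
\[
\varrho:=\inf\Big\{v\le t:\int_0^vJ(t-u)\bar X_u\dd u\ge y\Big\}\wedge t,
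\]
\[
Y_j:=\min\Big\{1,\frac1{a_j\tau(a_j)}\int_{s_j}^{s_{j+1}}\bar X_u\one_{\{u\le\varrho\wedge T_1\}}\dd u\Big\}.
\]
We have $J(t-u)\le J(r_j/2)$ for $u\in[s_j,s_{j+1}]$. Hence $\sum_jY_j\ge1$ on $\{R_t(0+)>y,\ T_1>t\}$.

For $j\ge1$ and $s\in[s_{j-1},s_j]$, the variable $Y_j$ vanishes on $\{\varrho\le s\}\in\F_s$. So Lemma~\ref{lem:area} gives
\begin{equation}\label{eq:Yj}
\E Y_j\lesssim\frac1{m(a_j)}\bigg(r_j+\E\Big[\one_{\{\varrho>s\}}\int_0^{2r_j}R_s(x)\dd x\Big]\bigg).
\end{equation}
We average this over $s$. For $u\le s_j$,
\[
\frac1{r_j}\int_{s_{j-1}\vee u}^{s_j}\big(L(s-u)-L(s+2r_j-u)\big)\dd s\lesssim r_jJ(t-u).
\]
Indeed, if $t-u\ge4r_j$, the integrand is at most $2r_jJ((t-u)/2)$. If $t-u<4r_j$, the left-hand side is at most $r_j^{-1}\int_0^{r_j}L\le r_j^{-\gamma}$. Consequently, the average of the expectation in \eqref{eq:Yj} is
\[
\lesssim r_j\,\E\int_0^\varrho J(t-u)\bar X_u\dd u\le r_jy.
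\]
Since $r_j$ is a constant multiple of $(a_j\tau(a_j))^{1/(1+\gamma)}$, we obtain
\[
\E Y_j\lesssim r_j/m(a_j)\lesssim q(a_j)^\theta.
\]
For $j=0$ the same bound follows from Lemma~\ref{lem:area} with $s=0$.

Finally, $a_j\tau(a_j)=2^{1+\gamma}a_{j+1}\tau(a_{j+1})$, the function $\tau$ is non-decreasing, and $\tau(a)a^{-1/(2H)}$ is non-increasing. Thus the ratios $a_j/a_{j+1}$ lie in a fixed compact subset of $(1,\infty)$, and $q\ge q(a_j)/4$ on $[a_{j+1},a_j]$. Therefore
\[
\P(R_t(0+)>y)\le\P(T_1\le t)+C\int_0^{a_0}q(a)^\theta\frac{\dd a}a.
\]
As $t\downarrow0$ we have $a_0\to0$. Both terms then tend to $0$, by continuity of $\bar X$ and by \eqref{eq:conv}.
\end{proof}

\subsection{Alternating immigration}\label{sub:alt}

Let $\sigma(x):=\sgn(x)\rho(|x|)$ and $\sigma_n(x):=\sgn(x)\min\{\rho(|x|),n|x|\}$. The functions $\sigma_n$ are odd, Lipschitz and of linear growth uniformly in $n$, and they converge uniformly to $\sigma$. For bounded progressive $f$, let $X^n[f]$ be the solution of $X=K*(f\dd t+\sigma_n(X)\dd B)$. The difference of two such solutions solves a linear equation with bounded $\beta$. Hence Lemma~\ref{lem:pos} and the oddness of $\sigma_n$ give
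\begin{equation}\label{eq:comp}
|f|\le f'\quad\Longrightarrow\quad|X^n[f]|\le X^n[f'].
\end{equation}

We shall use a standard compactness argument. Suppose that $n_k\to\infty$, that the $f_k$ are uniformly bounded, and that $\int_0^tf_k\to\mu't$ uniformly in $(t,\omega)$ for a constant $\mu'$. By the BDG and Gr\"onwall inequalities and Kolmogorov's criterion, some H\"older norm of $X^{n_k}[f_k]$ has moments of all orders, bounded in $k$. So the sequence is tight in $C([0,T])$, jointly with $B$ and with any second sequence of this kind. Along a convergent subsequence, $B$ remains a Brownian motion in the filtration generated by the limits. The stochastic integrals converge jointly with their integrands and integrators by \cite[Theorem~2.2]{KP91}, so \eqref{eq:mass} passes to the limit. Each limit therefore solves $X=K*(\mu'\dd t+\sigma(X)\dd B)$.

\begin{proof}[Proof of Theorem~\ref{thm:non}~(i)]
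Let $\ell:=\mu_0$ if $\mu_0>0$, and $\ell:=1$ otherwise. Put $\bar X^n:=X^n[2\ell]\ge0$. Along a subsequence, which we fix, $\bar X^n$ converges in law to a non-negative solution $\bar X$ of \eqref{eq:Xbar}. By Proposition~\ref{prop:quiet}, there is $t_0\in(0,T]$ such that $\P(R^{\bar X}_t(0+)<\ell/8)\ge3/4$ for all $t\le t_0$.

Let $N\in\mathbb N$ and $\Delta:=t_0/N$. Call a grid point $t\in\{0,\Delta,\dots,t_0-\Delta\}$ \emph{quiet} if
\[
\int_0^\Delta R_t^{\bar X^n}(x)\dd x<\frac{\ell\Delta}8.
\]
This is an open condition on the path of $\bar X^n$, and $\bar X$ satisfies it with probability at least $3/4$. So we can choose $n=n(N)\ge N$ such that each grid point is quiet with probability at least $1/2$.

Let $0=S_0<S_1<\cdots$ be the quiet grid points in increasing order, with $S_k:=t_0$ once they are exhausted. These are stopping times. Define
\[
f:=\ell\sum_{k:\,S_k<t_0}(-1)^k\one_{[S_k,S_k+\Delta)},\qquad X^\pm:=X^n[\mu_0\pm f],\qquad D:=X^+-X^-.
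\]
Then $|\int_0^tf|\le\ell\Delta$ for all $t$. By \eqref{eq:comp}, $|D|\le2\bar X^n$, and $X^\pm\ge0$ if $\mu_0>0$. By \eqref{eq:mass}, $L*D=2\int_0^\cdot f+Z$ for a square-integrable martingale $Z$.

Suppose that $S_k<t_0$, and let $d_k:=S_{k+1}-S_k\ge\Delta$. Since $S_k$ is quiet and $R^{\bar X^n}_{S_k}$ is non-increasing,
\[
\int_0^{d_k}|R^D_{S_k}|\le\int_0^{d_k}R^{|D|}_{S_k}\le\frac{\ell d_k}4.
\]
Applying \eqref{eq:split} first to $|D|$ and then to $D$, we get
\begin{align*}
(L*|D|)(S_{k+1})-(L*|D|)(S_k)
&\ge(-1)^k(L*D_{S_k+\cdot})(d_k)-\frac{\ell d_k}4\\
&\ge2\ell\Delta+(-1)^k(Z_{S_{k+1}}-Z_{S_k})-\frac{\ell d_k}2.
\end{align*}
Sum over $k$ and take expectations. The expected number of quiet grid points is at least $N/2$, and $\sum_kd_k=t_0$. Hence
\begin{equation}\label{eq:sep}
\E\big(L*|X^+-X^-|\big)(t_0)\ge\ell t_0-\frac{\ell t_0}2=\frac{\ell t_0}2.
\end{equation}

Now let $N\to\infty$. Along a subsequence, $(X^+,X^-,B)$ converges in law to two solutions of $X=K*(\mu_0\dd t+\sigma(X)\dd B)$ together with their common Brownian motion. By uniform integrability, \eqref{eq:sep} holds for the limits, so they differ with positive probability. They are non-negative if $\mu_0>0$. If $\mu_0=0$, at least one of them has a law different from that of the zero solution.
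\end{proof}

\subsection{The drift}

The remaining statement is deterministic and essentially classical, cf.\ \cite{Gri81}.

\begin{proof}[Proof of Theorem~\ref{thm:non}~(ii)]
For $\epsilon>0$, the Picard iterates for $x=\epsilon+K*\varkappa(x)$, started at the constant $\epsilon$, increase to a continuous solution $x^\epsilon$. It is non-decreasing in both $t$ and $\epsilon$. In particular,
\[
x^\epsilon(t+d)\ge\varkappa(x^\epsilon(t))\,d^\gamma/\gamma.
\]
So $x^\epsilon$ passes from the level $2^{-k-1}$ to the level $2^{-k}$ within a time $\lesssim(2^{-k}/\varkappa(2^{-k}))^{1/\gamma}$. These times are summable because \eqref{eq:osgood} fails. Hence there is $k_0$ such that $x^\epsilon(T)\ge2^{-k_0}$ for all $\epsilon>0$. As $\epsilon\downarrow0$, the functions $x^\epsilon$ decrease to a solution of $x=K*\varkappa(x)$ with $x(T)>0$.
\end{proof}

\end{document}
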